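# The sharp Sobolev threshold for the motion of a compressible liquid with free surface boundary.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

A body of compressible liquid, surrounded by vacuum, occupies at time $t$ a bounded domain $\Omega_t\subset\mathbb R^3$ with boundary $\Gamma_t$. Its velocity $v$ and density $\rho$ obey Euler's equations
$$\rho D_tv+\nabla p=0,\qquad D_t\rho+\rho\operatorname{div}v=0\quad\text{in }\Omega_t,\qquad D_t=\partial_t+v\cdot\nabla, \tag{1.1}$$
and on the free surface
$$p=0\ \text{ on }\Gamma_t,\qquad D_t\ \text{ is tangent to }\ \textstyle\bigcup_t\{t\}\times\Gamma_t. \tag{1.2}$$
The pressure $p(\rho)$ is any smooth function on $(0,\infty)$ with $p'>0$ that vanishes at some $\bar\rho>0$. We use the enthalpy $h=\int_{\bar\rho}^\rho p'(r)r^{-1}dr$ as unknown and write $e(h)=\log\rho$ and $c^2=p'(\rho)=1/e'(h)$. Then
$$D_tv+\nabla h=0,\qquad e'(h)D_th+\operatorname{div}v=0,\qquad h|_{\Gamma_t}=0. \tag{1.3}$$

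By (1.3), each $h_j=D_t^jh$ can be expressed through space derivatives of $v$ and $h$. The compatibility conditions on the data say that these expressions vanish on the boundary. With $N$ the exterior unit normal, we also impose the physical condition on the Taylor coefficient:
$$a=-\partial_Nh\ge c_0>0\quad\text{on }\Gamma_t. \tag{1.4}$$

Lindblad [L1] showed that the equations linearized at a smooth solution satisfying (1.4) are well posed in Sobolev spaces, with constants depending on that solution. In [L2] he obtained smooth solutions of the nonlinear problem by a Nash–Moser iteration. Other constructions and estimates at higher regularity are in [T, CHS, LL, GLL, WZZ].

The lowest regularity reached so far is due to T. Luo and R. Zhang [LZ]. They proved existence, uniqueness and continuous dependence for
$$\Gamma\in H^s,\qquad v\in H^s,\qquad h\in H^{s+1/2},\qquad \operatorname{div}v\in H^{s-1/2},\tag{1.5}$$
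when $s>3$, giving the details for a linear pressure law. For incompressible liquids the range is $s>5/2$, see [WZZZ, IPTT], and [LZ] leave open whether it can be reached in the compressible case. We prove that for every pressure law the problem is well posed in the spaces (1.5) for all $s>5/2$, and that $5/2$ is optimal.

To describe the data, fix a smooth domain $\Omega_*$ diffeomorphic to a ball, with boundary $\Gamma_*$ and unit normal $n_*$. We use coordinates $x=y+zn_*(y)$, $y\in\Gamma_*$, valid for $|z|<10z_*$. The free surfaces are graphs $z=\eta(y)$ with $\eta$ in the set $\Lambda\subset H^{5/2}(\Gamma_*)$ given by
$$\|\eta\|_{L^\infty}<z_*,\qquad \|N-n_*\|_{L^\infty}<\varepsilon_*,\qquad \|\eta\|_{H^{5/2}}<R_* .$$
Here $\varepsilon_*$ is a small absolute constant and $R_*$ is arbitrary. Any $H^s$ domain diffeomorphic to a ball is of this form, with $\Gamma_*$ a smoothing of its boundary.

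Let $H^\theta_D(\Omega)$, $0\le\theta<3/2$, consist of the functions whose extension by zero is in $H^\theta(\mathbb R^3)$. For $s>5/2$ let $k\ge3$ be the integer with $0<s+\frac12-k\le1$. The space $\mathcal H^s$ consists of the states $U=(\eta,v,h)$ with $\eta\in\Lambda$, $h_j|_\Gamma=0$ for $j<k$, and
$$\|U\|_s=\|\eta\|_{H^s}+\|v\|_{H^s}+\|\nabla h\|_{H^{s-1/2}}+\|\operatorname{div}v\|_{H^{s-1/2}}+\|h_k\|_{H_D^{s+1/2-k}}<\infty. \tag{1.6}$$
This is the space used in [LZ]. The conditions amount to (1.5) and $h_j|_\Gamma=0$ for $j<s$, together with $h_s\in H^{1/2}_{00}$ when $s$ is an integer. Convergence in $\mathcal H^s$ means convergence of the five quantities in (1.6), pulled back to $\Omega_*$ by the map (2.1) below.

We call $U$ *$K$-bounded* if $\|U\|_s\le K$, $a\ge1/K$, $1/K\le\rho\le K$, and $\eta$ has distance at least $1/K$ from the complement of $\Lambda$.

**Theorem 1.1.** *Let $s>5/2$. For each $K$ there are $T>0$ and $C$, depending only on $K,s,p,\Lambda$, with the following property. For every $K$-bounded $U_0\in\mathcal H^s$, the problem (1.1)–(1.2) has a solution $U\in C([0,T],\mathcal H^s)$ with $U(0)=U_0$. Each $U(t)$ is $C$-bounded, and*
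$$\int_0^T\|D_ta\|^2_{L^\infty(\Gamma_t)}\,dt\le C. \tag{1.7}$$
*The solution is unique among those for which $\eta,v,h$ are $C^1$ up to the boundary and $|\eta|<z_*$. The map $U_0\mapsto U$ is continuous into $C([0,T],\mathcal H^s)$. If $U_0$ is smooth and compatible to all orders, then $U$ is smooth on $[0,T]$.*

**Theorem 1.2.** *Let $3/2<s\le5/2$. There are smooth data $(\Omega,v,h)$, compatible to all orders and satisfying (1.4), and divergence free $\psi^n\in C_c^\infty(\Omega)$ with $\|\psi^n\|_{H^s}\to0$, for which the following holds. The solution with data $(\Omega,v+\psi^n,h)$ is smooth on an interval $[0,t_n]$ with $t_n\to0$, it satisfies (1.4) uniformly in $n$, and $\|v^n(t_n)\|_{H^s}\to\infty$.*

The linearized equations of [L1], for a displacement $X$, are
$$D_t^2X+(X\cdot\nabla)\nabla h-\nabla\big(X\cdot\nabla h+c^2\operatorname{div}X\big)=0,\qquad \operatorname{div}X|_\Gamma=0. \tag{1.8}$$
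The basic estimate for them now holds with a constant that depends only on the low norm.

**Corollary 1.3.** *If the solution in Theorem 1.1 is smooth, then every smooth solution of (1.8) satisfies $E(t)\le CE(0)$ on $[0,T]$, with $C$ depending only on $K,s,p,\Lambda$. Here*
$$E=\|D_tX\|_{L^2}+\|X\|_{L^2}+\|\operatorname{div}X\|_{L^2}+\|X\cdot N\|_{L^2(\Gamma)}.$$

We treat only three dimensions, and we do not decide whether the extra half derivative on $h$ is necessary. The only nonlinear free boundary result we use is the following one. It is also the only place where the topology of $\Omega_*$ matters.

**Theorem A** ([L2]). *Smooth data on a domain diffeomorphic to a ball, which are compatible to all orders and satisfy (1.4), give a smooth solution on some interval $[0,T]$, $T>0$.*

Here is the idea of the proof. The energy of the surface waves contains $a$, so its derivative contains $D_ta$, whose main part is $-\partial_Nh_1$. Since $h_1\in H^{s-1/2}$, the trace theorem puts $D_ta$ in $H^{s-2}(\Gamma)$, which embeds in $L^\infty$ only for $s>3$. However, only the time integral of $\|D_ta\|_{L^\infty}$ is needed, and $h_1$ solves a wave equation with Dirichlet conditions. On smooth domains the normal derivative of such a solution gains half a derivative in $L^2_t$, see [LLT].

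Our boundary is little better than $C^{1,1/2}$, and differentiating along it loses the whole gain. In section 4 we differentiate instead along smooth fields that are only almost tangential. This gives the gain at the single level $H^2\to L^2_tH^1(\Gamma)$. As $H^1(\Gamma)$ just fails to embed in $L^\infty$, interpolation with the ordinary trace theorem then gives (1.7) for every $s>5/2$.

The remaining estimates are arranged to use nothing more. As in [L1], we separate a wave equation (section 3) from a divergence free part (section 5). The surface is described by its mean curvature, as in [SZ, WZZ, LZ]. The a priori bound (section 6) is proved in Sobolev spaces with a slowly varying weight, a form of frequency envelope used in [KTz]. This one bound gives the lifespan, the persistence of smoothness and the continuous dependence. Uniqueness (section 7) uses a variant of the distance functionals of [IPTT, LZ] that involves the Taylor coefficient of only one of the two solutions.

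## 2. Sobolev spaces with a weight and elliptic estimates.

Fix $s>5/2$ and put $\delta=\min\{\frac1{16},\frac12(s-\frac52)\}$ and $s_0=s-\delta>5/2$. A *weight* is a function $m$ of $\lambda=1,2,4,\dots$ with
$$m(1)=1,\qquad 2^s\le m(2\lambda)/m(\lambda)\le2^{s+1/4}.$$
With $P_\lambda$ the Littlewood–Paley projections, set
$$\|f\|^2_{H^{m-i}}=\sum_\lambda\lambda^{-2i}m(\lambda)^2\|P_\lambda f\|_{L^2}^2 .$$
One may think of $m$ as an exponent in $[s,s+\frac14]$. Spaces on $\Omega$ are defined by restriction, $H_D^{m-i}$ by extension by zero, and spaces on $\Gamma$ through the parametrization by $\Gamma_*$. We write $\|U\|_m$ for (1.6) with $m$ in place of $s$ and the same $k$. *No constant below depends on $m$.*

**Lemma 2.1.** *Let $d=3$ on $\Omega$ and $d=2$ on $\Gamma$.*

*(a) A linear operator that is bounded $H^{r-i}\to H^{r-j}$ for some $r<s$ and for some $r>s+\frac14$ is bounded $H^{m-i}\to H^{m-j}$.*

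*(b) $\|fg\|_{H^{m-l}}\le C\|f\|_{H^{m-i}}\|g\|_{H^{m-j}}$ if $l\ge\max(i,j)$, $i+j-l<s-d/2$ and $i+j<2s$.*

*(c) If $s-i>d/2$, composition with a smooth function preserves bounded sets of $H^{m-i}$.*

*Proof.* Local charts and the universal extension operator [R] reduce matters to $\mathbb R^d$. They also make the scale $H_D$ a retract of the scale on $\mathbb R^3$, so (a) applies to it as well.

Part (a) is Schur's test for the blocks $P_\lambda TP_\mu$.

For (b), normalize both factors. Bernstein's inequality gives $\|P_{\le\lambda}f\|_{L^\infty}\le C\sum_{\mu\le\lambda}\mu^{d/2+i-s}\le C\lambda^{l-j}$, which handles one paraproduct. The other is symmetric. The high-high interactions contribute at frequency $\lambda$ at most
$$C\lambda^{d/2}\sum_{\mu\gtrsim\lambda}\mu^{i+j}m(\mu)^{-2}\le C\lambda^{d/2+i+j-s}m(\lambda)^{-1},$$
and $d/2+i+j-s<l$.

For (c), Meyer's paralinearization writes $F(f)-F(0)=L_ff$, where $L_f$ is bounded on every $H^r$, $r>0$, in terms of $\|f\|_{L^\infty}$. Now apply (a). ∎

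Let $\langle D\rangle=(1-\Delta_{\Gamma_*})^{1/2}$. Choose a cutoff $\chi$ supported in $|z|<10z_*$, with $\chi=1$ near $0$ and $|\chi'|\le1/(4z_*)$. For $\gamma$ small in terms of $\Gamma_*$ and $R_*$,
$$\Phi_\eta(y,z)=\big(y,\ z+\chi(z)e^{-\gamma^2z^2\langle D\rangle^2}\eta(y)\big) \tag{2.1}$$
is a diffeomorphism of $\mathbb R^3$ taking $\Omega_*$ to $\Omega$. Moreover $\|\Phi_\eta-\mathrm{id}\|_{H^{r+1/2}}\le C\|\eta\|_{H^r}$.

We write $\Delta^{-1}$ for the inverse of the Dirichlet Laplacian, $g_H$ for the harmonic extension of $g$, and $\mathcal Ng=\partial_Ng_H$. We use the following standard facts, see [SZ, IPTT, IKT]. They hold for any $s_0>5/2$, with bounds depending only on $\Lambda$ and $\|\eta\|_{H^{s_0}}$. The maps
$$f\mapsto(\Delta f,f|_\Gamma):\ H^r(\Omega)\to H^{r-2}(\Omega)\times H^{r-1/2}(\Gamma),\qquad 1\le r\le s_0+\tfrac12, \tag{2.2}$$
$$1+\mathcal N:\ H^r(\Gamma)\to H^{r-1}(\Gamma),\qquad \tfrac12\le r\le s_0, \tag{2.3}$$
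$$1-\Delta_\Gamma:\ H^r(\Gamma)\to H^{r-2}(\Gamma),\qquad 1\le r\le s_0, \tag{2.4}$$
are isomorphisms. By (2.2) and the trace theorem,
$$\partial_N\Delta^{-1}:\ H^r(\Omega)\to H^{r+1/2}(\Gamma)\quad\text{is bounded for }-\tfrac12<r\le s_0-\tfrac32. \tag{2.5}$$
Composition with $\Phi_\eta^{\pm1}$ is bounded on $H^r$ for $0\le r\le s_0+\frac12$, and is strongly continuous in $\eta\in H^{s_0}$. Transport by a field $v\in L^\infty_tH^{s_0}$ is bounded on $H^r$ for $0\le r\le s_0$. Since $s+\frac14<s_0+\frac12$, Lemma 2.1(a) gives each weighted version of these facts that is used below.

Let $\nabla^\top$ be the tangential gradient, $\kappa=\operatorname{div}_\Gamma N$ the mean curvature and $\Pi=I-N\otimes N$. We recall the identities
$$D_tN=-N_i\nabla^\top v^i,\qquad D_t\kappa=-N\cdot\Delta_\Gamma v-2\nabla^\top N:\nabla^\top v, \tag{2.6}$$
$$\Delta_\Gamma N=\nabla^\top\kappa-|\nabla^\top N|^2N,\qquad \Delta_\Gamma f=\Pi:\nabla^2f-\kappa\,\partial_Nf, \tag{2.7}$$
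$$[D_t,\Delta]f=-\Delta v\cdot\nabla f-2\,\partial_iv^j\,\partial_i\partial_jf. \tag{2.8}$$

In sections 3–5, $U$ is a smooth solution on $[0,T]$, $T\le1$, with $\eta\in\Lambda$, $a\ge1/(2K)$ and $1/(2K)\le\rho\le2K$. Constants may depend on $K$. Let $M=\sup_t\|U(t)\|_m$. Let $M_-$ be the supremum over $t$ of the first four terms of this norm, with $m-\delta$ in place of $m$. We write $f=O(H^{m-i})$ if the norm of $f$ in this space is at most $C(M)$, and $f=O_-(H^{m-i})$ if it is at most $C(M_-)$.

## 3. Estimates for the wave equation.

Taking the divergence of the first equation in (1.3) and applying $D_t$ repeatedly gives
$$e'h_{j+2}-\Delta h_j=f_j,\qquad h_j|_\Gamma=0, \tag{3.1}$$
where
$$f_0=\partial_iv^l\partial_lv^i-e''h_1^2,\qquad f_{j+1}=D_tf_j+[D_t,\Delta]h_j-e''h_1h_{j+2}.$$

**Lemma 3.1.** *We have*

- *$h_j=O(H^{m+1/2-j})$ for $1\le j\le k+1$,*
- *$f_j=O(H^{m-1-j})$ for $j\le k-1$,*
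- *$f_k=O(H^{m-1/2-k})$.*

*The same holds with $m-\delta$ and $O_-$.*

*Proof.* Give $\partial^\alpha v$, $|\alpha|\ge1$, the *order* $|\alpha|-1$. Give $\partial^\alpha h_j$ the order $\max(|\alpha|+j-\frac32,0)$, and smooth functions of $h$ the order $0$. The order of a product is the sum of the orders of its factors.

If the bounds on the $h_j$ that occur are known, a factor of order $\ell$ is $O(H^{m-1-\ell})$. The same then holds for a product of order $\ell\le k-\frac12$. This follows from Lemma 2.1(b), since $1<s_0-\frac32$ and $2+\ell<2s_0$.

Commuting $D_t$ with $\partial^\alpha$ and using $D_tv=-\nabla h$, we see that $D_t$ raises the order by at most $1$. It raises it by at most $\frac12$ when it falls on $\partial^\alpha v$, $\nabla h$, $h_1$ or a function of $h$.

Now $f_0$ has order $0$. All terms of $f_1$ have order at most $\frac12$, except $\Delta v\cdot\nabla h$, which has order $1$. The terms $[D_t,\Delta]h_j$ and $h_1h_{j+2}$ have order $j+\frac12$ for $j\ge1$. Hence $f_j$ has order at most $j-\frac12$ for $j\ge2$.

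Finally, $f_j$ involves only $h_0,\dots,h_{j+1}$. So the bounds on $h_j$ follow by induction from $h_1=-c^2\operatorname{div}v$ and (3.1). ∎

Let $\mathcal X^\theta=(H^{1+\theta}\cap H^1_0)\times H_D^\theta$. By (2.2), these spaces form an interpolation scale for $0\le\theta<3/2$. Consider the linear system
$$D_t\varphi=g,\qquad D_tg=c^2\Delta\varphi,\qquad \varphi|_\Gamma=0. \tag{3.2}$$
Its coefficients are smooth, so it has smooth solutions for a dense set of data in $\mathcal X^\theta$.

**Lemma 3.2.** *The solution operator of (3.2) between two times in $[0,T]$ is bounded on $\mathcal X^\theta$ by $C(M_-)$, for each $0\le\theta<3/2$.*

*Proof.* For $\theta=0$, differentiate $\int(e'g^2+|\nabla\varphi|^2)\,dx$. The main terms cancel because $g|_\Gamma=0$. The others involve only the bounded quantities $\nabla v$ and $h_1$.

The pair $(g,c^2\Delta\varphi)$ solves (3.2) with the source $[D_t,c^2\Delta]\varphi$ in the second equation. Let $1\le\theta<3/2$. By (2.8), this source is bounded in $H^{\theta-1}=H_D^{\theta-1}$ by $C(M_-)\|\varphi\|_{H^{1+\theta}}$. So the bound for $\theta-1$ implies the bound for $\theta$, by (2.2) and Gronwall's lemma. We obtain first $\theta=1$, then $0<\theta<1$ by interpolation, and then $1<\theta<3/2$. ∎

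Write $\mathcal X=\mathcal X^{m+1/2-k}$. Since $0<s+\frac12-k$ and $s+\frac34-k<\frac32$, Lemma 3.2 also holds on $\mathcal X$.

**Proposition 3.3.** *Let $\varphi=\Delta^{-1}(e'h_{k+1})$. Then*
$$D_t\varphi=h_k+R,\qquad D_th_k=c^2\Delta\varphi, \tag{3.3}$$
*where $(\varphi,h_k)$ and $(R,0)$ are $O(\mathcal X)$. Consequently*
$$\|(\varphi,h_k)(t)\|_{\mathcal X}\le C(M_-)\big(\|(\varphi,h_k)(0)\|_{\mathcal X}+C(M)T\big).$$

*Proof.* By Lemma 3.1 and (2.2), $\varphi$ obeys the same bound as $h_{k-1}$. Applying $D_t$ to $\Delta\varphi=e'h_{k+1}$ and using (3.1) gives
$$\Delta R=f_k+e''h_1h_{k+1}-[D_t,\Delta]\varphi,\qquad R|_\Gamma=0.$$
The right side has order $k-\frac12$, so it is $O(H^{m-1/2-k})$. Now use (2.2) and Duhamel's formula. ∎

## 4. The time derivative of the Taylor coefficient.

**Lemma 4.1.** *Let $(\varphi,g)$ solve (3.2) on $[\tau,T]$, and put $b=\partial_N\Delta^{-1}(e'g)$. For $0\le\theta\le1$,*
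$$\int_\tau^T\|b\|^2_{H^{1+\theta/2}(\Gamma_t)}\,dt\le C(M_-)\,\|(\varphi,g)(\tau)\|^2_{\mathcal X^\theta}. \tag{4.1}$$

*Proof.* For $\theta=1$ this follows from Lemma 3.2 and (2.5) with $r=1$. By interpolation it remains to treat $\theta=0$, and we may assume that the solution is smooth.

Normalize its $\mathcal X^0$ norm at time $\tau$ to be $1$, and let $u=\Delta^{-1}(e'g)=O_-(H^2)$. Applying $D_t$ to $\Delta u=e'g$ gives
$$\Delta(D_tu-\varphi)=e''h_1g-[D_t,\Delta]u=O_-(L^2).$$
Thus $D_tu=\varphi+O_-(H^2)$, while $D_t\varphi=c^2\Delta u$. The Cartesian derivatives $u_i=\partial_iu$ and $\varphi_i=\partial_i\varphi$ therefore satisfy
$$D_tu_i=\varphi_i+O_-(H^1),\qquad e'D_t\varphi_i=\Delta u_i+O_-(L^2). \tag{4.2}$$

Let $Y$ be a smooth, time independent vector field equal to $n_*(y)$ for $|z|\le z_*$. Let $A=I-Y\otimes Y$, and put
$$J=\int_{\Omega_t}e'A^{ij}\varphi_i\,Y\cdot\nabla u_j\,dx,\qquad |J|\le C(M_-).$$
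By (4.2), up to terms bounded by $C(M_-)$,
$$\frac{dJ}{dt}=\int_{\Omega_t}A^{ij}\big(\Delta u_i\,Y\cdot\nabla u_j+e'\varphi_i\,Y\cdot\nabla\varphi_j\big)\,dx .$$
We integrate both terms by parts. The second produces the boundary term $\frac12\int_\Gamma e'(Y\cdot N)A^{ij}\varphi_i\varphi_j\,dS\ge0$. Hence
$$\frac{dJ}{dt}\ge\int_{\Gamma_t}Q\,dS-C(M_-),\qquad Q=A^{ij}\Big(\partial_Nu_i\,Y\cdot\nabla u_j-\tfrac12(Y\cdot N)\nabla u_i\cdot\nabla u_j\Big). \tag{4.3}$$

On $\Gamma$ we have $\nabla u=bN$ and $\Delta u=e'g=0$. With $\beta=\nabla^\top b$, it follows that
$$\nabla^2u=N\otimes\beta+\beta\otimes N+O(|b||\nabla^\top N|).$$
If $Y=N$ and the last term is dropped, then $Q=|\beta|^2-\frac12|\beta|^2$. Since $|Y-N|<\varepsilon_*$, a sufficiently small $\varepsilon_*$ gives
$$Q\ge\tfrac14|\beta|^2-C|b|^2|\nabla^\top N|^2 .$$
Both $b$ and $\nabla^\top N$ are $O_-(H^{1/2}(\Gamma))$, and $H^{1/2}(\Gamma)\subset L^4(\Gamma)$. Integrating (4.3) in time proves (4.1) for $\theta=0$. ∎

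**Proposition 4.2.** *We have $D_ta=O_-(H^{s_0-2}(\Gamma))$, and*
$$\int_0^T\|D_ta\|^2_{H^{1+\delta}(\Gamma_t)}\,dt\le C(M). \tag{4.4}$$

*Proof.* From $\nabla h=-aN$ on $\Gamma$ and $N\cdot D_tN=0$ we get
$$D_ta=-\partial_Nh_1-aN\cdot\partial_Nv. \tag{4.5}$$
The first claim follows from the trace theorem.

For (4.4) we use section 3 with the exponent $\frac52+2\delta\le s$, for which $k=3$. By (3.1),
$$\partial_Nh_1=\partial_N\Delta^{-1}(e'h_3)-\partial_N\Delta^{-1}f_1 .$$
Since $f_1=O(H^{1/2+2\delta})$, the last term is $O(H^{1+2\delta}(\Gamma))$ by (2.5). So is the last term of (4.5). The pair $(\varphi,h_3)$ solves (3.3) with data and source that are $O(\mathcal X^{2\delta})$. Duhamel's formula, Minkowski's inequality and (4.1) with $\theta=2\delta$ bound the remaining term. ∎

## 5. The divergence free part and the curvature.

Let $PW=W-\nabla\Delta^{-1}\operatorname{div}W$ be the projection onto divergence free fields used in [L1]. Put $\mathcal TW=N\cdot PW|_\Gamma$. Then
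$$\mathcal T\nabla f=\mathcal N(f|_\Gamma). \tag{5.1}$$

**Lemma 5.1.** *For $0\le r\le s_0-1$, the operators*
$$\mathcal T,\ [D_t,\mathcal T]:H^r(\Omega)\to H^{r-1/2}(\Gamma),\qquad [D_t,\mathcal N]:H^{r+1/2}(\Gamma)\to H^{r-1/2}(\Gamma)$$
*are bounded by $C(M_-)$.*

*Proof.* By (2.2), $P$ is bounded on $H^r$. The bound for $\mathcal T$ follows by interpolation between the normal trace of divergence free fields ($r=0$) and the ordinary trace ($r=s_0-1$).

Write $Z=PW=W-\nabla f$, with $f|_\Gamma=0$. The modified Lie derivative
$$\hat Z=D_tZ-Z\cdot\nabla v+(\operatorname{div}v)Z$$
is divergence free, so $N\cdot\hat Z=\mathcal T\hat Z$. By (2.6), $D_t(N\cdot Z)=N\cdot\hat Z-(\operatorname{div}_\Gamma v)N\cdot Z$. Also $D_t\nabla f=\nabla D_tf-(\nabla v^i)\partial_if$, and $\mathcal T\nabla D_tf=0$. Therefore
$$[D_t,\mathcal T]W=\mathcal T\big((\nabla v^i)\partial_if-Z\cdot\nabla v+(\operatorname{div}v)Z\big)-(\operatorname{div}_\Gamma v)\,\mathcal TW .$$
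Here $\nabla v$ is a multiplier on $H^r(\Omega)$, and its trace is a multiplier on $H^{r-1/2}(\Gamma)$.

Finally, (5.1) gives $[D_t,\mathcal N]g=[D_t,\mathcal T]\nabla g_H-\mathcal T((\nabla v^i)\partial_ig_H)$. ∎

**Lemma 5.2.** *For $\frac12\le r\le s_0-1$, the solution operator of*
$$D_t\xi=-\sigma,\qquad D_t\sigma=a\mathcal N\xi\qquad\text{on }\Gamma_t \tag{5.2}$$
*is bounded on $H^r(\Gamma)\times H^{r-1/2}(\Gamma)$ by $C(M_-)\exp(C(M)T^{1/2})$.*

*Proof.* In Lagrangian coordinates (5.2) is a linear system with smooth coefficients, and it is solved by the usual regularization. Only the size of the bound is at issue.

Let $B(t)=1+\|D_ta\|_{H^{1+\delta}}$. By (4.4), $\int_0^TB\,dt\le C(M)T^{1/2}$. By Proposition 4.2, $D_ta$ is a multiplier on $L^2(\Gamma)$ and on $H^{s_0-2}(\Gamma)$, of norm at most $C(M_-)B$.

For $r=\frac12$, use the energy $\int_\Gamma(a^{-1}\sigma^2+\xi\mathcal N\xi+\xi^2)\,dS$. The main terms in its derivative cancel because $\mathcal N$ is symmetric. By Lemma 5.1, the rest is at most $C(M_-)B$ times the energy.

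The pair $(a\mathcal N\xi,a\mathcal N\sigma)$ solves (5.2) with sources $[D_t,a\mathcal N]\xi$ and $[D_t,a\mathcal N]\sigma$. For $0\le r'\le s_0-2$, this commutator maps $H^{r'+1}$ to $H^{r'}$ with norm at most $C(M_-)B$. By (2.3) and Gronwall's lemma, the bound for $r$ thus implies the bound for $r+1$, provided $r+1\le s_0-1$. We obtain $r=\frac32$, then $\frac12<r<\frac32$ by interpolation, and the remaining values by induction. ∎

We next show that the curvature solves (5.2) with admissible sources. Let $\nu=N_H$, extend $\Pi$ to $\Omega$ as $I-\nu\otimes\nu$, and set
$$W=\Pi^{ij}\partial_i\partial_jv,\qquad \Psi=\Pi^{ij}\partial_i\partial_jh,\qquad \sigma=\mathcal TW.$$
By (2.7), $\Psi|_\Gamma=-a\kappa$.

**Lemma 5.3.** *We have*
$$D_tW+\nabla\Psi=O(H^{m-2}),\qquad \operatorname{div}W=O(H^{m-5/2}), \tag{5.3}$$
$$D_t\kappa=-\sigma+O(H^{m-2}(\Gamma)),\qquad D_t\sigma=a\mathcal N\kappa+O(H^{m-5/2}(\Gamma)). \tag{5.4}$$
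*Also $\operatorname{div}W=O_-(H^{m-5/2-\delta})$.*

*Proof.* By (2.2), $\nu=O(H^{m-1/2})$. So $\nu$ may be counted like $\nabla h$ in the proof of Lemma 3.1. Its material derivative has boundary value $D_tN=O(H^{m-3/2}(\Gamma))$, and $\Delta D_t\nu=-[D_t,\Delta]\nu$ has order $\frac32$. Hence $D_t\nu=O(H^{m-1})$, and $D_t\nu$ may be given order $0$.

The sum $D_tW+\nabla\Psi$ consists of terms $D_t\Pi\,\nabla^2v$, $\nabla\Pi\,\nabla^2h$ and $\Pi\,\nabla v\,\nabla^2v$, all of order $1$. The terms of $\operatorname{div}W$ are $\Pi:\nabla^2\operatorname{div}v$ and $\nabla\Pi\,\nabla^2v$, and the latter has order $\frac32$. This gives (5.3) and the last claim.

By (2.6) and (2.7),
$$D_t\kappa=-\sigma-\partial_N\Delta^{-1}\operatorname{div}W+\kappa N\cdot\partial_Nv-2\nabla^\top N:\nabla^\top v .$$
The second term is $O(H^{m-2})$ by (5.3) and (2.5). The last two are products of $H^{m-2}(\Gamma)$ and $H^{m-3/2}(\Gamma)$, to which Lemma 2.1(b) applies.

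By Lemma 5.1, (5.1) and (5.3), $D_t\sigma=\mathcal N(a\kappa)+O(H^{m-5/2})$. Comparing $(a\kappa)_H$ with $a_H\kappa_H$ gives
$$\mathcal N(a\kappa)=a\mathcal N\kappa+\kappa\mathcal Na-2\,\partial_N\Delta^{-1}(\nabla a_H\cdot\nabla\kappa_H).$$
Here $\kappa$ and $\mathcal Na$ are $O(H^{m-2}(\Gamma))$, so their product is $O(H^{m-5/2}(\Gamma))$. Also $\nabla a_H=O(H^{m-3/2})$ and $\nabla\kappa_H=O(H^{m-5/2})$, so their product is $O(H^{m-3})$. Since $s-3>-\frac12$, (2.5) applies to it. This proves (5.4). ∎

To keep track of the part of $W$ that is not a gradient, define $q$ by $D_tq=-\Psi$, $q|_{t=0}=0$, and let $\tilde W=W-\nabla q$. Then
$$D_t\tilde W=(\nabla v^i)(W-\tilde W)_i+O(H^{m-2}),\qquad D_tq|_\Gamma=a\kappa. \tag{5.5}$$
The vorticity $\omega=\operatorname{curl}v$ satisfies
$$D_t\omega=\omega\cdot\nabla v-\omega\operatorname{div}v=O(H^{m-1}). \tag{5.6}$$

## 6. The a priori bound.

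With $\varphi$ as in Proposition 3.3, put
$$\mathcal E=\|(\varphi,h_k)\|_{\mathcal X}+\|\kappa\|_{H^{m-2}}+\|\sigma\|_{H^{m-5/2}}+\|\tilde W\|_{H^{m-2}}+\|q\|_{L^2(\Gamma)}+\|\omega\|_{H^{m-1}} .$$
We have $\mathcal E(0)\le C(\|U(0)\|_m)$. Proposition 3.3, Lemma 5.2 and (5.4)–(5.6) give
$$\mathcal E(t)\le C(M_-)\,e^{C(M)T^{1/2}}\big(\mathcal E(0)+C(M)T\big). \tag{6.1}$$

**Lemma 6.1.** $\|U(t)\|_m\le C(M_-,\mathcal E(t))$.

*Proof.* In this proof "$f\in H^{m-i}$" means that the norm is at most $C(M_-,\mathcal E)$.

*The divergence.* By Lemma 3.1, $f_j=O_-(H^{m-3/2-j})$ for $j\le k-1$. By (3.1),
$$h_{k-1}=\varphi-\Delta^{-1}f_{k-1},\qquad h_j=\Delta^{-1}(e'h_{j+2}-f_j).$$
Descending induction gives $h_j\in H^{m+1/2-j}$ for $1\le j\le k$. Thus $\operatorname{div}v=-e'h_1\in H^{m-1/2}$ and $\Delta h=e'h_2-f_0\in H^{m-3/2}$.

*The surface.* We have $|\nabla^\top N|^2N=O_-(H^{m-5/2-\delta})$ and $\nabla^\top\kappa\in H^{m-3}$. So (2.7) and (2.4) give $N\in H^{m-1}(\Gamma)$. Since $\nabla\eta$ is a smooth function of $(y,\eta,N)$, Lemma 2.1(c) gives $\eta\in H^m$.

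*The enthalpy.* The function $G=\nu\cdot\nabla h$ equals $-a$ on $\Gamma$, and
$$\Delta G=\nu\cdot\nabla\Delta h+2\nabla\nu:\nabla^2h\in H^{m-5/2},$$
$$\partial_NG=-aN\cdot\mathcal NN+\Delta h+a\kappa\in H^{m-2}(\Gamma).$$
Here we used $\nabla\nu:\nabla^2h=O_-(H^{m-2-\delta})$ and $a=O_-(H^{m-1-\delta})$. By (2.5),
$$\mathcal Na=\partial_N\Delta^{-1}\Delta G-\partial_NG\in H^{m-2}(\Gamma),$$
so $a\in H^{m-1}(\Gamma)$ by (2.3). Now $\nabla h|_\Gamma=-aN\in H^{m-1}(\Gamma)$ and $\Delta\nabla h\in H^{m-5/2}$. So $\nabla h\in H^{m-1/2}$ by (2.2).

*The velocity.* By (5.1), $\mathcal Nq=\sigma-\mathcal T\tilde W\in H^{m-5/2}(\Gamma)$. Together with the $L^2(\Gamma)$ bound on $q$, this gives $q\in H^{m-3/2}(\Gamma)$. Also $\Delta q=\operatorname{div}W-\operatorname{div}\tilde W\in H^{m-3}$. Hence $q\in H^{m-1}$ and $W=\tilde W+\nabla q\in H^{m-2}$.

Since $s-2>\frac12$, we may take the trace of $W$. This gives $\Delta_\Gamma v=W-\kappa\partial_Nv\in H^{m-5/2}(\Gamma)$, and so $v|_\Gamma\in H^{m-1/2}(\Gamma)$ by (2.4). Finally $\Delta v=\nabla\operatorname{div}v-\operatorname{curl}\omega\in H^{m-2}$, and (2.2) gives $v\in H^m$. ∎

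**Theorem 6.2.** *For $s>5/2$ and each $K$ there are $T>0$ and $K'$, independent of $m$, with the following property. Suppose that $U$ is a smooth solution, that $U(0)$ is $K$-bounded and that $\|U(0)\|_m\le K$. Then, for $t\le T$ in its interval of existence, $U(t)$ is $K'$-bounded and $\|U(t)\|_m\le K'$. Moreover (4.4) holds with a constant depending only on $K$.*

*Proof.* We use a continuity argument. Suppose that the standing assumptions of section 2 hold on $[0,T]$, with $M\le M_1$.

The functions $\eta$, $v\circ\Phi_\eta$, $\nabla h\circ\Phi_\eta$ and $(\operatorname{div}v)\circ\Phi_\eta$ have time derivatives bounded in $L^2$ by $C(M_1)$. For $i\ge0$ and $\vartheta=\delta/(s+\frac14)$, Hölder's inequality gives
$$\|f\|_{H^{m-i-\delta}}\le C\|f\|_{L^2}^\vartheta\|f\|_{H^{m-i}}^{1-\vartheta}.$$
So these functions change by at most $C(M_1)T^\vartheta$ in the norms that define $M_-$.

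If $T$ is small in terms of $M_1$ and $K$, it follows that $M_-\le C(K)$, and that the conditions on $\eta$, $a$ and $\rho$ hold with a margin. For such $T$, (6.1) gives $\mathcal E\le C(K)$. Then Lemma 6.1 gives $M\le K'$, where $K'$ depends on $K$ but not on $M_1$. We take $M_1=2K'$. ∎

## 7. Uniqueness and the linearized equations.

**Proposition 7.1.** *Let $U\in C([0,T],\mathcal H^s)$ be a solution satisfying (1.4), with $D_ta\in L^1_tL^\infty$. Let $(\eta',v',h')$ be a solution with the same data that is $C^1$ up to the boundary and has $|\eta'|<z_*$. Then the two solutions coincide.*

*Proof.* Put $F=z-\eta(t,y)$ and $\zeta=\eta'-\eta$. Extend $v$ across $\Gamma$ as an even function of $F$, and $h$ as an odd function of $F$. The extensions are Lipschitz in $(t,x)$. Since $h\in H^{s+1/2}\subset C^{1,1/2}$ vanishes on $\Gamma$, the gradient $\nabla h$ differs from its boundary value by $O(|F|^{1/2})$ on both sides.

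In the coordinates $(y,F)$, the coefficients of $D_t$ are Lipschitz in $F$, and the coefficient of $\partial_F$ vanishes at $F=0$. Thus $D_tv$ takes the same value at $F$ and at $-F$, up to $O(|F|)$. For $F>0$ we obtain
$$D_tv+\nabla h=O(F^{1/2}),\qquad |D_th|+|\operatorname{div}v|=O(1). \tag{7.1}$$

On $\Omega'$ let $w=v'-v$, $\pi=h'-h$ and $E_1=\frac12\int_{\Omega'}(|w|^2+e'(h')\pi^2)\,dx$. Subtracting the equations, integrating by parts and using (7.1), we get
$$\frac{dE_1}{dt}\le CE_1-\int_{\Gamma'}\pi\,w\cdot N'\,dS+C\int_{\Omega'\setminus\Omega}\big(F^{1/2}|w|+|\pi|\big)\,dx .$$
In $\Omega'\setminus\Omega$ we have $|\pi|\le C|\zeta|$, and $w$ differs from its value on $\Gamma'$ by $O(|\zeta|)$. On $\Gamma'$ we have $\pi=\alpha\zeta+O(|\zeta|^{3/2})$, where $\alpha(t,y)=aN\cdot n_*\ge c_0/2$. Therefore
$$\frac{dE_1}{dt}\le CE_1-\int_{\Gamma'}\alpha\zeta\,w\cdot N'\,dS+C\int_{\Gamma'}\big(\zeta^2+|\zeta|^{3/2}|w|\big)\,dS. \tag{7.2}$$
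By Young's inequality, $|\zeta|^{3/2}|w|\le C(\zeta^2+|w|^3)$. Since $w$ is Lipschitz, the divergence theorem gives $\int_{\Gamma'}|w|^3dS\le C\int_{\Omega'}|w|^2dx$.

Next let $E_2=\int(1_{\Omega'}-1_\Omega)\,\alpha F\,dx$, which is comparable to $\|\zeta\|_{L^2}^2$. By the transport formula,
$$\frac{dE_2}{dt}=\int_{\Gamma'}\alpha\zeta\,w\cdot N'\,dS+\int(1_{\Omega'}-1_\Omega)\big(D_t(\alpha F)+\alpha F\operatorname{div}v\big)\,dx. \tag{7.3}$$
We have $D_tF=O(|F|)$ and $|D_t\alpha|\le C(1+\|D_ta\|_{L^\infty}+|F||\nabla_y\alpha|)$. So the last integral is at most
$$C(1+\|D_ta\|_{L^\infty})E_2+C\|\zeta\|_{L^4}^3\|\nabla_y\alpha\|_{L^4}.$$
Here $\alpha\in H^{s-1}\subset W^{1,4}$. Since $\zeta$ is Lipschitz on a two dimensional surface, $\|\zeta\|_{L^\infty}\le C\|\zeta\|_{L^2}^{1/2}$. Hence $\|\zeta\|_{L^4}^3\le C\|\zeta\|_{L^2}^{9/4}\le CE_2$.

The integrals of $\alpha\zeta\,w\cdot N'$ in (7.2) and (7.3) cancel, so
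$$\frac d{dt}(E_1+E_2)\le C(1+\|D_ta\|_{L^\infty})(E_1+E_2).$$
Gronwall's lemma finishes the proof. ∎

*Proof of Corollary 1.3.* Put $w=D_tX-X\cdot\nabla v$, $\pi=-c^2\operatorname{div}X-X\cdot\nabla h$ and $\xi=X\cdot N$. From (1.3) and (1.8),
$$D_tw+\nabla\pi=-w\cdot\nabla v,\qquad D_t(e'\pi)+\operatorname{div}w=-e'\,w\cdot\nabla h.$$
On $\Gamma$ we have $\pi=a\xi$ and $D_t\xi=w\cdot N+\xi\,N\cdot\partial_Nv$. The quantity
$$\int_{\Omega_t}(|w|^2+e'\pi^2+|X|^2)\,dx+\int_{\Gamma_t}a\xi^2\,dS$$
is comparable to $E^2$. The boundary terms $\pm2a\xi\,w\cdot N$ in its derivative cancel, and the rest is at most $C(1+\|D_ta\|_{L^\infty})E^2$. Now use (1.7). ∎

## 8. The compatibility conditions.

The corrections below are in the spirit of [RM] and [LZ].

**Proposition 8.1.** *Smooth states that are compatible to all orders are dense in $\mathcal H^s$.*

*Proof.* Let $U\in\mathcal H^s$. Choose smooth $\eta^n<\eta$ converging to $\eta$ in $H^s$, and write $\Phi_n=\Phi_{\eta^n}$. Mollify $v$ and $h$ at a scale smaller than the distance from $\Omega^n$ to $\Gamma$. This gives smooth states for which the first four quantities in (1.6) converge after pulling back. By the product estimates in Lemma 3.1, also $h_j^n\circ\Phi_n\to h_j\circ\Phi_\eta$ in $H^{s+1/2-j}$ for $j\le k$.

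We now enforce $h_j^n|_{\Gamma^n}=0$ successively for $j=0,1,2,\dots$. By (1.3),
$$h_j=c^j\Delta^{j/2}h+\cdots\quad(j\text{ even}),\qquad h_j=-c^{j+1}\Delta^{(j-1)/2}\operatorname{div}v+\cdots\quad(j\text{ odd}). \tag{8.1}$$
The dots stand for products of at least two derivatives of $(v,h)$, with $j$ derivatives in all and with coefficients smooth in $h$.

Put $d=-z$, and let $f$ be a smooth function on $\overline{\Omega}_*$ with $\partial_d^if|_{\Gamma_*}=0$ for $i<j$. Add $f\circ\Phi_n^{-1}$ to $h^n$ if $j$ is even, and add $(fn_*)\circ\Phi_n^{-1}$ to $v^n$ if $j$ is odd. By (8.1), this leaves $h_i^n|_{\Gamma^n}$ unchanged for $i<j$. It changes $h^n_j\circ\Phi_n$ on $\Gamma_*$ by $\mu\,\partial_d^jf$. Here $\mu=1$ if $j=0$. Otherwise $\mu$ is a nonvanishing smooth function of $y$, $d$, $\Phi_n$, $\nabla\Phi_n$ and $h^n\circ\Phi_n$, so $\mu^{\pm1}$ are bounded in $H^{s-1/2}$ near $\Gamma_*$.

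*The case $j<s$.* The trace of $h_j^n\circ\Phi_n$ tends to $0$ in $H^{s-j}(\Gamma_*)$. By the inverse trace theorem on $\Omega_*$, we can cancel it with a function $f$ that tends to $0$ in $H^{s+1/2}$.

*The case $j=s$.* Take $g^n\in C_c^\infty(\Omega_*)$ converging to $h_s\circ\Phi_\eta$ in $H^{1/2}_D$. With a cutoff $\chi_1$ equal to $1$ near $\Gamma_*$, put
$$\psi=\chi_1\mu^{-1}(g^n-h_s^n\circ\Phi_n),\qquad f=\chi\,(\partial_d+\langle D\rangle)^{-j}\psi,$$
where the inverse is taken with zero Cauchy data at $d=0$. Then $\psi\to0$ in $H^{1/2}$, and $\|f\|_{H^{s+1/2}}\le C\|\psi\|_{H^{1/2}}$.

Consider the maps that take $\psi$ to $\partial_d^jf-\psi$ and to the other derivatives of $f$ of order $j$. They are bounded $L^2\to L^2$ and $H^1\to H_0^1$, and hence $H^{1/2}\to H_D^{1/2}$.

All remaining terms in the change of $h^n_s\circ\Phi_n$ contain a derivative of $f$ of order less than $j$. The extension of $f$ by zero is bounded in $H^{s+1/4}(\mathbb R^3)$ by $C\|\psi\|_{H^{1/2}}$. So the product law on $\mathbb R^3$ bounds these terms in $H^{1/2}_D$ by $C\|\psi\|_{H^{1/2}}$.

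The change is therefore $\mu\psi+o(1)$ in $H_D^{1/2}$. The corrected $h_s^n\circ\Phi_n$ vanishes on $\Gamma_*$ and converges to $h_s\circ\Phi_\eta$ in $H_D^{1/2}$.

*The case $j>s$.* Now keep $n$ fixed, and use $f=d^j\chi(d/\varepsilon_j)\psi_j(y)$, with $\psi_j$ chosen to cancel the trace. The norm of $f$ in $H^r$ is $O(\varepsilon_j^{\,j+1/2-r})$. We can therefore make its norm in $H^{(s+j+1)/2}$ as small as we please. If $\varepsilon_j\to0$ fast enough, the corrections sum in $C^\infty$ and change the state by less than $1/n$ in the first four norms. If $s$ is an integer, they change $h_s^n$ by an arbitrarily small amount in $H_0^1$.

If $s$ is not an integer, the norm of $H_D^{s+1/2-k}$ is equivalent to that of $H^{s+1/2-k}$ on the functions considered. So in all cases the fifth quantity in (1.6) converges as well. ∎

## 9. The proofs of the theorems.

*Proof of Theorem 1.1.* Suppose first that $U_0$ is smooth and compatible to all orders. Theorem A gives a smooth solution on a maximal interval $[0,T^*)$. Let $T$ be given by Theorem 6.2 with $m(\lambda)=\lambda^s$, and assume that $T^*\le T$. The solution is then $K'$-bounded on $[0,T^*)$.

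We claim that a bound in $\mathcal H^r$ on $[0,T^*)$, for some $r\ge s$, implies a bound in $\mathcal H^{r+1/4}$. To see this, apply Theorem 6.2 with the exponent $r$, starting at a time $t_0$ close to $T^*$, and with the weight
$$m(\lambda)=\lambda^r\max(1,\lambda/\lambda_0)^{1/4}.$$
Since $U(t_0)$ is smooth, $\|U(t_0)\|_m\le C\|U(t_0)\|_r$ for large $\lambda_0$. The time given by Theorem 6.2 is thus independent of $t_0$, and it reaches $T^*$ if $t_0$ is close enough to $T^*$. The resulting bound on $\|U\|_m$ controls $\|U\|_{r+1/4}$. (If $k$ increases by one, the new last term in (1.6) has exponent at most $\frac14$ and is bounded by Lemma 3.1.)

It follows that all derivatives of the solution are bounded. So it extends smoothly to $t=T^*$, where it is compatible to all orders and satisfies (1.4). Theorem A continues it further, which is a contradiction. Hence $T^*>T$.

Now let $U_0\in\mathcal H^s$ be $K$-bounded, and let $U_0^n\to U_0$ be smooth and compatible to all orders. Such a sequence exists by Proposition 8.1. The pulled back quantities form precompact sets, so their high frequency tails are uniformly small. Hence there is a weight with
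$$\lambda^{-s}m(\lambda)\to\infty,\qquad \|U_0^n\|_m\le C(K)\quad\text{for large }n.$$
By the first part and Theorem 6.2, the solutions $U^n$ exist on an interval $[0,T]$ that depends only on $K$, and $\|U^n(t)\|_m\le C(K)$ there.

The pulled back quantities of $U^n(t)$ therefore stay in compact subsets of the spaces in (1.6). The first four are uniformly Lipschitz in time with values in $L^2$, and they determine the fifth continuously in $H^{s+1/2-k}$. By the Arzelà–Ascoli theorem, a subsequence converges in $C([0,T],\mathcal H^s)$. The limit is a solution with data $U_0$. It satisfies (1.7) by (4.4), (4.5) and Fatou's lemma. Proposition 7.1 gives uniqueness, so the whole sequence converges.

Finally, let $U_0^n\to U_0$ be any sequence of $K$-bounded data. By what was just proved, we can choose smooth compatible data within $1/n$ of $U_0^n$ whose solution is within $1/n$ of $U^n$ in $C([0,T],\mathcal H^s)$. These smooth solutions converge to $U$, and hence so does $U^n$. ∎

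*Proof of Theorem 1.2.* We use the following fact about the incompressible Euler equations in $\mathbb R^3$.

$(*)$ *For $0<s\le\frac52$ and $\varepsilon>0$ there is a divergence free $\psi\in C_c^\infty$ with $\|\psi\|_{H^s}\le\varepsilon$, whose solution $V$ is smooth up to a time $t^*\le\varepsilon$ at which $\|V(t^*)\|_{\dot H^s}\ge1/\varepsilon$.*

For $s<\frac52$ this is Theorem 1.1 of X. Luo [Lu]. For $s=\frac52$, Bourgain and Li [BL] construct a solution $V_\infty$ on $[0,1]$ with bounded, compactly supported vorticity and arbitrarily small data in $H^{5/2}$, which is not in $L^\infty([0,\varepsilon],\dot H^{5/2})$ for any $\varepsilon>0$. Approximate its data in $H^{5/2}$ by divergence free fields in $C_c^\infty$. If $(*)$ failed, the corresponding smooth solutions would be bounded in $H^{5/2}$. Their vorticity would be bounded in BMO, so they would exist up to time $\varepsilon$ by [KT]. They would converge to $V_\infty$ in $L^2$ by Yudovich's stability estimate. Then $V_\infty$ would be bounded in $H^{5/2}$, a contradiction.

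Let $\Omega$ be the unit ball. Start with $v=0$ and a smooth $h$ that equals a constant $h_*$ for $|x|\le\frac12$ and has $h=0$, $\partial_Nh<0$ on $\Gamma$. Correct these data near $\Gamma$ for all $j\ge2$, as in the last case of Proposition 8.1. Theorem A gives a smooth solution. By finite speed of propagation, it equals $(0,h_*)$ in $|x|\le\frac14$ for a short time.

Given $\varepsilon$ and $\psi$ as in $(*)$, put $\mu=\ell^{s-3/2}$ with $\ell$ small. Solve the first two equations of (1.3) in all of $\mathbb R^3$ with data $(\mu\psi(x/\ell),h_*)$. Write the solution as
$$v=\mu\tilde v(\mu t/\ell,x/\ell),\qquad h=h_*+\mu\tilde h(\mu t/\ell,x/\ell).$$
Then
$$(\partial_t+\tilde v\cdot\nabla)\tilde v+\mu^{-1}\nabla\tilde h=0,\qquad e'(h_*+\mu\tilde h)(\partial_t+\tilde v\cdot\nabla)\tilde h+\mu^{-1}\operatorname{div}\tilde v=0,$$
with data $(\psi,0)$.

This is the incompressible limit of [KM], since $\mu\to0$ as $\ell\to0$. Let $p_V$ be the pressure of $V$. The difference $(\tilde v-V,\tilde h-\mu p_V)$ solves a symmetric hyperbolic system with data and source of size $O(\mu)$, and its singular terms are skew with constant coefficients. So for small $\ell$ the solution is smooth on $[0,t^*]$, and $\tilde v\to V$ in every Sobolev norm.

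The scaling preserves the $\dot H^s$ norm. The initial velocity therefore has $H^s$ norm at most $C\varepsilon$. At time $\ell^{5/2-s}t^*\le\varepsilon$, the velocity has $\dot H^s$ norm at least $1/(2\varepsilon)$.

For small $\varepsilon$ and $\ell$, this solution equals $(0,h_*)$ outside $|x|\le\frac18$ up to that time. We insert it into the region $|x|\le\frac14$ of the free boundary solution. The result is a smooth solution of (1.1)–(1.2) that is unchanged near the free surface. Taking $\varepsilon=1/n$ proves the theorem. ∎
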